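\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[A priori integral curvature estimates]{A priori integral curvature estimates for submanifolds with integrable mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total mean curvature of a closed $n$-dimensional submanifold of Euclidean space bounds the integral of $|A|^{1/n}$, for every topology and codimension, and that $1/n$ is the largest such exponent. The estimate belongs to a family of Michael--Simon inequalities weighted by curvature, which we also prove for integral varifolds.
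\end{abstract}
\maketitle

\section{Introduction}

The Sobolev inequality
\begin{equation}\label{MS}
\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}\le C(n)\Big(\int_\Sigma(|\nabla f|+f|H|)+\int_{\partial\Sigma}f\Big)
\end{equation}
on submanifolds of Euclidean space goes back to Allard \cite{Al} and Michael--Simon \cite{MS}. It shows that the mean curvature alone controls the area. We will show that the same right hand side also controls the full second fundamental form.

Let $X:\Sigma^n\to\R^N$ be a smooth immersion, where $n\ge2$ throughout. We write $A=D^2X$ for its second fundamental form and $H=\Delta X$ for its mean curvature vector. The problem is to decide for which $p>0$ there is an estimate
\begin{equation}\label{problem}
\int_\Sigma|A|^p\le C\Big(n,p,|\Sigma|,\int_\Sigma|H|\Big)
\end{equation}
for all closed $\Sigma$. For a function on a flat torus, the Calder\'on--Zygmund theory bounds the Hessian in $L^p$ by the Laplacian in $L^1$ for every $p<1$. In \eqref{problem} the metric depends on the unknown, and $\Sigma$ may have arbitrarily many sheets and handles.

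For surfaces, the Gauss--Bonnet formula and its local version by Ilmanen \cite{Il} bound $\int|A|^2$ in terms of $\int|H|^2$, the area and the genus. Without a topological hypothesis, the closest results that we know are qualitative. Menne \cite{Me}, following work of Sch\"atzle \cite{Sc} in codimension one, proved that an integral varifold of locally bounded first variation has an approximate second fundamental form almost everywhere. Santilli \cite{Sa1} obtained this for rectifiable varifolds with bounded mean curvature and density bounded below. These theorems do not assert any integrability of $A$.

At a point of $\Sigma$, let $a_1\ge\cdots\ge a_{N-n}\ge0$ be the singular values of the map $y\mapsto\langle A,y\rangle$ from normal vectors to symmetric bilinear forms. Set
\[
J_0=1,\qquad J_k=a_1\cdots a_k .
\]
Then $J_1\le|A|\le nJ_1$, and $J_k>0$ exactly where the first normal space has dimension at least $k$. Our main theorem says that on this set $\Sigma$ satisfies a Sobolev inequality of dimension $n+k$.

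\begin{theorem}\label{main}
Let $\Sigma$ be a compact $n$-manifold, possibly with boundary, immersed in $\R^N$. Let $0\le k\le N-n$ and $d=n+k$. Then every smooth positive function $f$ on $\Sigma$ satisfies
\begin{equation}\label{mainineq}
\Big(\int_\Sigma J_k^{\frac1{d-1}}f^{\frac d{d-1}}\Big)^{\frac{d-1}d}\le C\Big(\int_\Sigma(|\nabla f|+f|H|)+\int_{\partial\Sigma}f\Big),
\end{equation}
where $C$ depends only on $n$ and $k$.
\end{theorem}

The case $k=0$ is \eqref{MS}. The case $k=1$, together with an example, gives a complete answer to \eqref{problem}.

\begin{theorem}\label{sharp}
If $0<p\le\frac1n$, then every closed immersed $\Sigma^n\subset\R^N$ satisfies
\begin{equation}\label{CZ}
\int_\Sigma|A|^p\le C(n)\Big(\int_\Sigma|H|\Big)^{\frac{n-p}{n-1}}.
\end{equation}
On the other hand, there are closed embedded hypersurfaces $\Sigma_l\subset\R^{n+1}$ such that
\[
|\Sigma_l|\to0,\qquad\int_{\Sigma_l}|H|\le C(n),\qquad\int_{\Sigma_l}|A|^p\to\infty\quad\text{for every }p>\tfrac1n.
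\]
\end{theorem}

We use the Alexandrov--Bakelman--Pucci method in the form given by Brendle \cite{Br}, who extended Cabr\'e's proof \cite{Ca} of the isoperimetric inequality to submanifolds. The Neumann problem and the map on the normal bundle in Section \ref{sec:sob} are adapted from \cite{Br}. That argument integrates a Jacobian over the normal vectors $y$ for which $D^2u-\langle A,y\rangle$ is nonnegative and has trace at most a prescribed function $t$. The new point is that this set of normal vectors is thin where $A$ is large: its width in the $i$-th singular direction is at most $2t/a_i$. Since $t$ is at our disposal, we can concentrate it where the curvature is large, and the thinness becomes an upper bound for a curvature integral. Averaging over random projections then removes the codimension from the constant.

We do not find the best constant in \eqref{mainineq}. For $k\ge2$ we prove that the power of $J_k$ is optimal only when $2k\le n$. The area ratios of our examples are unbounded, so we make no claim that $1/n$ remains optimal when these ratios are controlled.

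In Section \ref{sec:var} we extend the estimate to varifolds. This determines the exact integrability exponent of the second fundamental form in Menne's theorem.

\begin{theorem}\label{var}
Let $V$ be an integral $n$-varifold of locally bounded first variation in an open set $\Omega\subset\R^N$, with multiplicity $\Theta$. Let $0\le k\le N-n$ and $d=n+k$. For every nonnegative $f\in C_c^1(\Omega)$,
\begin{equation}\label{varineq}
\Big(\int J_k^{\frac1{d-1}}(\Theta f)^{\frac d{d-1}}d\Hm^n\Big)^{\frac{d-1}d}\le C(N)\Big(\int|\nabla^Vf|\,d\|V\|+\int f\,d\|\delta V\|\Big).
\end{equation}
In particular $|A|^{1/n}$ is locally $\|V\|$-integrable. There is a compactly supported integral $n$-varifold in $\R^{n+1}$ with finite first variation such that $\int|A|^p\,d\|V\|=\infty$ for every $p>\frac1n$.
\end{theorem}

Here optimal transport replaces the Neumann problem. Transport proofs of \eqref{MS} are due to Castillon \cite{Cas} and Brendle--Eichmair \cite{BE}. Tsiamis \cite{Ts} and Santilli \cite{Sa2} recently combined transport with second order rectifiability to prove isoperimetric inequalities for varifolds. We also use Serre's device \cite{Se} of testing a nonnegative tensor with controlled divergence against the Hessian of a Brenier potential.

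\section{Preliminary Lemmas}

We write $|Q|$ for the Hilbert--Schmidt norm of a matrix and $Q:Q'$ for the corresponding inner product.

\begin{defn}
For a linear map $\Lambda$ between Euclidean spaces, $J_k(\Lambda)$ is the product of its $k$ largest singular values, and $J_0(\Lambda)=1$.
\end{defn}

Equivalently, $J_k(\Lambda)$ is the operator norm of the $k$-th exterior power of $\Lambda$. So it is locally Lipschitz in $\Lambda$, and it does not increase when $\Lambda$ is composed with an orthogonal projection.

The curvature enters both proofs through the following lemma.

\begin{lem}\label{slice}
Let $\Lambda:\R^m\to\Sym^2(\R^n)$ be linear, $G\in\Sym^2(\R^n)$ and $t\ge0$. Let $K\subset\R^m$ be a measurable set of diameter at most $2$ such that
\[
G-\Lambda y\ge0\quad\text{and}\quad\tr(G-\Lambda y)\le t\qquad\text{for all }y\in K.
\]
Then for $0\le k\le m$,
\[
J_k(\Lambda)\int_K\det(G-\Lambda y)\,dy\le2^mn^{-n}t^{n+k}.
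\]
\end{lem}

\begin{proof}
We may assume $J_k(\Lambda)>0$. Choose orthonormal coordinates in which $|\Lambda y|^2=\sum a_i^2y_i^2$, with $a_1\ge\cdots\ge a_m\ge0$. The norm of a nonnegative matrix is at most its trace. Hence $|\Lambda(y-y')|\le2t$ for $y,y'\in K$. Thus $K$ lies in a box with sides $2t/a_i$ for $i\le k$ and $2$ for $i>k$, and
\[
|K|\le2^mt^k/J_k(\Lambda).
\]
By the arithmetic-geometric mean inequality, $\det(G-\Lambda y)\le(t/n)^n$ on $K$.
\end{proof}

Next let $(\Sigma,g)$ be a Riemannian $n$-manifold and $Y:\Sigma\to\R^{n+m}$ a smooth immersion, not necessarily isometric. All derivatives, traces, determinants and integrals on $\Sigma$ refer to $g$. We denote by $j=J_n(dY)$ the Jacobian of $Y$, and by $\mathcal N_x$ the orthogonal complement of $dY(T_x\Sigma)$.

Given $u\in C^2(\Sigma)$, let $\xi_0(x)$ be the vector in $dY(T_x\Sigma)$ determined by $\langle\xi_0,dY\rangle=du$. For $y\in\mathcal N_x$ set
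\begin{equation}\label{PhiQ}
\Phi(x,y)=\xi_0(x)+y,\qquad Q(x,y)=D^2u(x)-\langle D^2Y(x),\Phi(x,y)\rangle.
\end{equation}
The following computation appears in \cite{Br} for isometric $Y$.

\begin{lem}\label{jac}
The map $\Phi$ is $C^1$. Its Jacobian with respect to the measure $dy\,d\mathrm{vol}_g$ is $|\det Q|/j$.
\end{lem}

\begin{proof}
Take normal coordinates at $x$ and a local orthonormal frame $n_\alpha$ of $\mathcal N$, and write $y=\sum y_\alpha n_\alpha$. Differentiating $\langle\Phi,Y_i\rangle=u_i$ gives
\[
\langle\partial_{x_l}\Phi,Y_i\rangle=Q_{il}
\]
at $x$. So the projections of the vectors $\partial_{x_l}\Phi$ to $dY(T_x\Sigma)$ span a parallelepiped of volume $|\det Q|/j$. Since $\partial_{y_\alpha}\Phi=n_\alpha$, the differential of $\Phi$ is block triangular, and the lemma follows.
\end{proof}

\section{A weighted Sobolev inequality}\label{sec:sob}

We keep the notation of Lemma \ref{jac}. Define
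\[
\Lambda_x:\mathcal N_x\to\Sym^2(T_x\Sigma),\quad\Lambda_xy=\langle D^2Y(x),y\rangle,\qquad w(x)=j(x)J_k(\Lambda_x).
\]

\begin{theorem}\label{weighted}
Let $\Sigma$ be compact, $0\le k\le m$ and $d=n+k$. For a smooth positive function $f$ put
\[
L_Y=\int_\Sigma\big(|dY||\nabla f|+f|\Delta Y|\big)+\int_{\partial\Sigma}f|dY|.
\]
Then
\begin{equation}\label{weightedineq}
\int_\Sigma w^{\frac1{d-1}}f^{\frac d{d-1}}\le C(n,m)L_Y^{\frac d{d-1}}.
\end{equation}
\end{theorem}

\begin{proof}
Since $\frac d{d-1}>1$, it is enough to treat each component of $\Sigma$. So let $\Sigma$ be connected. Denote the left hand side of \eqref{weightedineq} by $I$, and assume $I>0$. The function
\[
t=\frac{L_Y}I\,(wf)^{\frac1{d-1}}
\]
is H\"older continuous, and $\int_\Sigma ft=L_Y$. This is the compatibility condition for the Neumann problem
\begin{equation}\label{neumann}
\begin{cases}
\dv(f\nabla u)=ft-|dY||\nabla f|-f|\Delta Y|&\text{in }\Sigma,\\
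\partial_\eta u=|dY|&\text{on }\partial\Sigma,
\end{cases}
\end{equation}
where $\eta$ is the outer conormal. By Schauder theory there is a solution $u\in C^{2,\alpha}(\Sigma)$ for some $\alpha>0$. With $\Phi$ and $Q$ as in \eqref{PhiQ}, define for interior points $x$
\[
K_x=\{y\in\mathcal N_x:\ |\Phi(x,y)|<1,\ Q(x,y)\ge0\}.
\]

Let $\xi$ belong to the open unit ball $B^{n+m}$. On $\partial\Sigma$ we have
\[
\partial_\eta(u-\langle Y,\xi\rangle)\ge(1-|\xi|)|dY|>0.
\]
So $u-\langle Y,\xi\rangle$ attains its minimum at an interior point $x$. The first and second order conditions there say that $\xi=\Phi(x,y)$ for some $y\in K_x$. The area formula and Lemma \ref{jac} now give
\begin{equation}\label{cover}
|B^{n+m}|\le\int_\Sigma\frac1{j(x)}\int_{K_x}\det Q(x,y)\,dy.
\end{equation}

If $y\in K_x$, then $du=\langle\Phi,dY\rangle$ implies $|\nabla u|\le|dY|$ at $x$. By \eqref{neumann},
\[
f\Delta u=ft-|dY||\nabla f|-f|\Delta Y|-\langle\nabla f,\nabla u\rangle\le f(t-|\Delta Y|).
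\]
Therefore
\[
\tr Q(x,y)=\Delta u-\langle\Delta Y,\Phi\rangle\le t(x).
\]
Where $w(x)=0$ we have $t(x)=0$. So $Q=0$ on $K_x$, and the inner integral in \eqref{cover} vanishes. Where $w(x)>0$ we apply Lemma \ref{slice} to $Q(x,y)=Q(x,0)-\Lambda_xy$. We obtain
\[
|B^{n+m}|\le2^mn^{-n}\int_{\{w>0\}}\frac{t^d}w=2^mn^{-n}\Big(\frac{L_Y}I\Big)^dI,
\]
which is \eqref{weightedineq}.
\end{proof}

\section{Proof of Theorem \ref{main}}

The choice $Y=X$ in Theorem \ref{weighted} already gives \eqref{mainineq} with a constant depending on $N$. To remove this dependence, we project to a space of fixed dimension.

\begin{proof}[Proof of Theorem \ref{main}]
Give $\Sigma$ the metric induced by $X$. Let $\Pi:\R^N\to\R^{2n+k}$ be a random matrix with independent standard Gaussian entries, and let $Y=\Pi X$.

The pairs $(e,\Pi)$, where $e$ is a unit tangent vector of $\Sigma$ and $\Pi\,dX(e)=0$, form a manifold of dimension
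\[
(2n-1)+(2n+k)(N-1)<(2n+k)N.
\]
Its image in the space of matrices has measure zero, so $Y$ is almost surely an immersion. Theorem \ref{weighted} applies with $m=n+k$, and we have $D^2Y=\Pi A$ and $\Delta Y=\Pi H$.

We first bound $w$ from below. Fix a point with $J_k>0$. Let $e_1,\dots,e_n\in\R^N$ be an orthonormal basis of the tangent space. Choose orthonormal normal vectors $\nu_1,\dots,\nu_k$ and orthonormal forms $S_1,\dots,S_k$ from the singular value decomposition, so that
\[
\langle A,z\rangle:S_i=a_i\langle z,\nu_i\rangle\qquad\text{for all }z\in\R^N.
\]
Then $\Lambda_xy:S_i=a_i\langle y,\Pi\nu_i\rangle$ for $y\in\mathcal N_x$. Composing $\Lambda_x$ with the projection to the span of the $S_i$, we find
\[
J_k(\Lambda_x)\ge a_1\cdots a_k\,\big|(\Pi\nu_1)^\perp\wedge\cdots\wedge(\Pi\nu_k)^\perp\big|,
\]
where $\perp$ is the projection to $\mathcal N_x$. Since $j=|\Pi e_1\wedge\cdots\wedge\Pi e_n|$, this gives
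\[
w\ge J_k\,\big|\Pi e_1\wedge\cdots\wedge\Pi e_n\wedge\Pi\nu_1\wedge\cdots\wedge\Pi\nu_k\big|.
\]
The $d$ vectors on the right are independent standard Gaussian vectors in $\R^{2n+k}$. Hence at every point
\begin{equation}\label{lower}
\E\,w^{\frac1{d-1}}\ge c(n,k)J_k^{\frac1{d-1}},\qquad c(n,k)>0.
\end{equation}

For the upper bound, note that $\E|dY|^2=n(2n+k)$ and $\E|\Delta Y|^2=(2n+k)|H|^2$. As $\frac d{d-1}\le2$, the inequalities of H\"older and Minkowski give
\begin{equation}\label{upper}
\Big(\E L_Y^{\frac d{d-1}}\Big)^{\frac{d-1}d}\le\sqrt{n(2n+k)}\Big(\int_\Sigma(|\nabla f|+f|H|)+\int_{\partial\Sigma}f\Big).
\end{equation}
Take the expectation of \eqref{weightedineq} and insert \eqref{lower} and \eqref{upper}. This proves \eqref{mainineq}.
\end{proof}

By approximation, \eqref{mainineq} holds for nonnegative Lipschitz functions with compact support on any immersed submanifold. We record three consequences.

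\begin{cor}\label{cor}
The following hold in every codimension.
\begin{enumerate}
\item If $\Sigma^n$ has no boundary and is properly immersed in $B_2\subset\R^N$, then
\begin{equation}\label{interior}
\int_{\Sigma\cap B_1}|A|^{\frac1n}\le C(n)\Big(|\Sigma|+\int_\Sigma|H|\Big)^{1+\frac1n}.
\end{equation}
\item If $\Sigma^n$ is a closed minimal submanifold of a unit sphere, then $\min_\Sigma|A|\le C(n)|\Sigma|$.
\item If $\Sigma^n\subset\R^N$ is complete and minimal, and $J_k\ge\kappa>0$, then every geodesic ball of radius $r$ has volume at least $c(n,k)\kappa\,r^{n+k}$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $k=1$ and a cutoff function. For (2), take $k=1$ and $f=1$. The Euclidean mean curvature has length $n$, so $\int_\Sigma|A|^{1/n}\le C|\Sigma|^{1+1/n}$. For (3), let $v(r)$ be the volume of the ball. Cutoff functions of the distance give $\kappa^{1/d}v^{(d-1)/d}\le Cv'$ for almost every $r$, and we integrate.
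\end{proof}

\section{Discussion of the exponents}\label{sec:ex}

\begin{proof}[Proof of Theorem \ref{sharp}]
Put $L=\int_\Sigma|H|$. Theorem \ref{main} with $f=1$ and $k=0,1$ gives
\[
|\Sigma|\le CL^{\frac n{n-1}},\qquad\int_\Sigma|A|^{\frac1n}\le CL^{\frac{n+1}n}.
\]
For $p\le\frac1n$ we have $\int|A|^p\le(\int|A|^{1/n})^{np}|\Sigma|^{1-np}$, and \eqref{CZ} follows.

For the examples we close up a large piece of a periodic minimal hypersurface. The Schwarz P surface is a nonflat embedded minimal surface in $\R^3$ that bounds a $\mathbb Z^3$-periodic domain. Let $\mathcal P\subset\R^{n+1}$ be its product with $\R^{n-2}$. Then $\mathcal P=\{F=0\}$ for a smooth $\mathbb Z^{n+1}$-periodic function $F$ having $0$ as a regular value.

Let $\chi$ be a smooth function that vanishes on $(-\infty,0]$, is positive on $(0,\infty)$, and tends to infinity at $+\infty$. For a positive integer $l$ and for $\sigma\in\{-1,0,1\}^{n+1}$, set
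\[
G_l(x)=\sum_i\big(\chi(-x_i)+\chi(x_i-l)\big),\qquad G^\sigma(x)=\sum_i\chi(\sigma_ix_i).
\]
By Sard's theorem there is $\tau>0$ which is, for every $\sigma$, a regular value of $-F/G^\sigma$ on $\{G^\sigma>0\}$. Since $DG^\sigma=0$ where $G^\sigma=0$, zero is then a regular value of every $F+\tau G^\sigma$.

On each closed unit cube of the lattice, $G_l$ agrees with an integer translate of some $G^\sigma$. Hence
\[
\widetilde\Sigma_l=\{F+\tau G_l=0\}
\]
is a smooth embedded hypersurface. Since $F$ is bounded, it lies within a fixed distance of $[0,l]^{n+1}$, and so it is compact. Up to translation, its intersections with the unit cubes belong to a finite list independent of $l$. Inside $[0,l]^{n+1}$ it coincides with $\mathcal P$, and it meets at most $Cl^n$ other cubes. Therefore
\[
|\widetilde\Sigma_l|\le Cl^{n+1},\qquad\int_{\widetilde\Sigma_l}|H|\le Cl^n,\qquad\int_{\widetilde\Sigma_l}|A|^p\ge c(p)\,l^{n+1}.
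\]
For $\Sigma_l=l^{-\frac n{n-1}}\widetilde\Sigma_l$ we get
\begin{equation}\label{example}
|\Sigma_l|+\operatorname{diam}\Sigma_l\le Cl^{-\frac1{n-1}},\qquad\int_{\Sigma_l}|H|\le C,\qquad\int_{\Sigma_l}|A|^p\ge c(p)\,l^{\frac{np-1}{n-1}},
\end{equation}
where the diameter is measured in $\R^{n+1}$. This proves the theorem.
\end{proof}

The power $1+\frac1n$ in \eqref{interior} is also optimal, even for embedded minimal hypersurfaces. Indeed, $\varepsilon\mathcal P\cap B_2$ has area comparable to $\varepsilon^{-1}$, and the left hand side of \eqref{interior} is comparable to $\varepsilon^{-1-1/n}$.

Now let $2\le2k\le n$. The product of $k$ Schwarz surfaces and $\R^{n-2k}$ is a $\mathbb Z^d$-periodic minimal submanifold of $\R^d$ with $J_k\not\equiv0$. By the coarea formula, some ball with radius between $l$ and $2l$ cuts out a piece with smooth boundary of measure at most $Cl^{d-1}$. On this piece $\int J_k^q\ge c(q)l^d$. After scaling by $l^{-\frac{d-1}{n-1}}$, the area and the measure of the boundary are bounded, while
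\[
\int J_k^q\ge c(q)\,l^{\frac{k((d-1)q-1)}{n-1}}.
\]
So no power $q>\frac1{d-1}$ of $J_k$ is controlled by the right hand side of \eqref{mainineq} with $f=1$.

\section{Estimates for varifolds}\label{sec:var}

We use the following known results.
\begin{enumerate}
\item[(a)] (Menne \cite[Theorem 1]{Me}.) An integral $n$-varifold $V$ of locally bounded first variation is covered, up to a $\|V\|$-null set, by countably many $n$-dimensional $C^2$ submanifolds $M_i$.
\item[(b)] (Brenier \cite{Bre}.) Let $B\subset\R^N$ be the open unit ball and $\rho\ge0$ a compactly supported function with integral $|B|$. There is a convex function on $B$ whose gradient pushes Lebesgue measure forward to $\rho\,dx$.
\item[(c)] (Alexandrov, see \cite[Theorem 14.25]{Vi}.) At almost every point, a convex function has a second order Taylor expansion and its subdifferential has the corresponding first order expansion.
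\item[(d)] (Coarea formula \cite[3.2.22]{Fe}.) Let $T$ be a Lipschitz map from a measurable set $W\subset B$ into an $n$-rectifiable Borel set $E$ of finite $\Hm^n$ measure. For measurable $\psi\ge0$,
\[
\int_W\psi\,J_n(\operatorname{ap}DT)\,d\xi=\int_E\int_{T^{-1}(x)}\psi\,d\Hm^{N-n}\,d\Hm^n(x).
\]
\end{enumerate}
Two $C^2$ submanifolds of dimension $n$ have the same tangent space and second fundamental form at $\Hm^n$-almost every common point. So (a) defines $A$ and $J_k$ almost everywhere. We denote by $P$ the orthogonal projection to the tangent space.

For a convex function $v$, we write $D^2v$ for the pointwise Hessian in (c). It is the density of the absolutely continuous part of the distributional Hessian $[D^2v]$, and the singular part is nonnegative.

\begin{proof}[Proof of Theorem \ref{var}]
Put $\theta=\Theta f$ and $\mu=f\|V\|$, and let $L$ be the sum of the two integrals on the right of \eqref{varineq}. Testing $\delta V$ with $f\zeta$ gives
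\begin{equation}\label{firstvar}
\int P:D\zeta\,d\mu\le L\sup|\zeta|\qquad\text{for all }\zeta\in C^1(\R^N,\R^N).
\end{equation}
By Lusin's theorem and monotone convergence, it is enough to bound
\[
I=\int_EJ_k^{\frac1{d-1}}\theta^{\frac d{d-1}}d\Hm^n,
\]
where $E$ is a finite disjoint union of compact sets $E_i\subset M_i$ on which $\theta$ and $J_k$ are continuous and positive. We may assume $I>0$. On $E$ define
\[
h=\frac{|B|}IJ_k^{\frac1{d-1}}\theta^{\frac d{d-1}},\qquad S=\frac\theta hP.
\]
Both are continuous, and the measure $\nu=h\,\Hm^n|_E$ has mass $|B|$.

\medskip
\noindent\textbf{Step 1.} We transport the ball to a mollification of $\nu$.

Let $\varphi_\varepsilon$ be an even mollifier supported in $B_\varepsilon$, and set
\[
\rho_\varepsilon=\nu*\varphi_\varepsilon,\qquad S_\varepsilon=\frac{(S\nu)*\varphi_\varepsilon}{\rho_\varepsilon}\quad\text{on }\{\rho_\varepsilon>0\}.
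\]
Then $\rho_\varepsilon S_\varepsilon\le(P\mu)*\varphi_\varepsilon$ as matrices. Let $v_\varepsilon$ be given by (b) for $\rho_\varepsilon$, with $v_\varepsilon(0)=0$. Its Legendre transform
\[
U_\varepsilon(x)=\sup_{\xi\in B}\big(\langle x,\xi\rangle-v_\varepsilon(\xi)\big)
\]
is convex and $1$-Lipschitz on $\R^N$.

The push-forward is absolutely continuous. So for almost every $\xi$, the expansions in (c) hold both for $v_\varepsilon$ at $\xi$ and for $U_\varepsilon$ at $Dv_\varepsilon(\xi)$. Since $x\in\partial v_\varepsilon(\xi')$ implies $\xi'\in\partial U_\varepsilon(x)$, the two Hessians are inverse to each other. Applying \eqref{firstvar} to $\zeta=D(U_\varepsilon*\varphi_\varepsilon)$, we obtain
\begin{equation}\label{epsbound}
\begin{aligned}
\int_BS_\varepsilon(Dv_\varepsilon):(D^2v_\varepsilon)^{-1}d\xi&=\int\rho_\varepsilon S_\varepsilon:D^2U_\varepsilon\,dx\\
&\le\int\big((P\mu)*\varphi_\varepsilon\big):d[D^2U_\varepsilon]\le L.
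\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Step 2.} We let $\varepsilon\to0$.

The $v_\varepsilon$ are uniformly Lipschitz. Along a subsequence they converge uniformly to a convex function $v$. Then $Dv_\varepsilon\to Dv$ almost everywhere, and $[D^2v_\varepsilon]\to[D^2v]$ locally weakly as measures. So $Dv$ pushes Lebesgue measure forward to $\nu$, and in particular $Dv\in E$ almost everywhere. Since $S_\varepsilon(x)$ is an average of values of $S$ within distance $\varepsilon$ of $x$,
\[
R_\varepsilon:=S_\varepsilon(Dv_\varepsilon)^{1/2}\longrightarrow R:=S(Dv)^{1/2}
\]
boundedly and almost everywhere.

For a matrix field $Z\in C_c(B,\R^{N\times N})$, the Cauchy--Schwarz inequality gives
\[
2Z:R_\varepsilon-ZZ^T:D^2v_\varepsilon\le R_\varepsilon^2:(D^2v_\varepsilon)^{-1}.
\]
We integrate and use \eqref{epsbound}. Replacing $D^2v_\varepsilon\,d\xi$ by $[D^2v_\varepsilon]$ only decreases the left hand side. In the limit,
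\begin{equation}\label{dual}
2\int_BZ:R\,d\xi-\int_BZZ^T:d[D^2v]\le L.
\end{equation}
By approximation in $L^2(d\xi+|[D^2v]|)$, this holds for bounded Borel $Z$ with compact support in $B$.

Fix $\delta>0$ and a compact subset of $B$ not charged by the singular part of $[D^2v]$. Take $Z=(D^2v+\delta\,\mathrm{Id})^{-1}R$ on this set and $Z=0$ elsewhere. Then $ZZ^T:D^2v\le Z:R$. Letting the compact set exhaust $B$ in measure, we deduce from \eqref{dual} that
\begin{equation}\label{limitbound}
\int_BS(Dv):(D^2v+\delta\,\mathrm{Id})^{-1}d\xi\le L\qquad\text{for every }\delta>0.
\end{equation}

Almost every $\xi\in B$ satisfies (c) for $v$ and is a density point of one of the sets $(Dv)^{-1}(E_i)$. At such a point the range of $D^2v(\xi)$ lies in $T_xM_i$, where $x=Dv(\xi)$. Let $\delta\to0$ in \eqref{limitbound}. By monotone convergence, $D^2v(\xi)$ is positive definite on $T_xM_i$ for almost every $\xi$, and its inverse $Q(\xi)$ on that space satisfies
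\begin{equation}\label{trace}
\int_B\frac\theta h(Dv)\,\tr Q\,d\xi\le L.
\end{equation}

\medskip
\noindent\textbf{Step 3.} We express $Q$ in terms of $A$.

Let $U$ be the Legendre transform of $v$. It is convex and Lipschitz, so its restriction to $M_i$ is locally semiconvex in $C^2$ charts. By (c), this restriction has a second order expansion at $\nu$-almost every point of $E_i$. Let $B'\subset B$ be a Borel set of full measure such that, for $\xi\in B'$, the pointwise conclusions of Step 2 hold at $\xi$ and this expansion holds at $Dv(\xi)$. Put
\[
K_x=\{\xi\in B':Dv(\xi)=x\}.
\]

Fix $x\in E_i$ with $K_x\ne\emptyset$. Write $M_i$ near $x$ as a graph
\[
\gamma(z)=x+z+\tfrac12A(z,z)+o(|z|^2),\qquad z\in T_xM_i.
\]
There are a tangent vector $b$ and a symmetric form $G$, depending only on $x$, such that
\[
U(\gamma(z))=U(x)+\langle b,z\rangle+\tfrac12G(z,z)+o(|z|^2).
\]
For $\xi\in K_x$ the function $\Psi(x')=U(x')-U(x)-\langle\xi,x'-x\rangle$ is nonnegative. Hence $P\xi=b$, and
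\begin{equation}\label{exp1}
\Psi(\gamma(z))=\tfrac12\big(G-\langle A,\xi\rangle\big)(z,z)+o(|z|^2).
\end{equation}
On the other hand, let $x'=Dv(\xi+\eta)\in E_i$ with $\eta$ small. Then $x'=\gamma(z)$ with $z=D^2v(\xi)\eta+o(|\eta|)$. The Legendre identity gives
\begin{equation}\label{exp2}
\Psi(x')=\langle\eta,x'\rangle-v(\xi+\eta)+v(\xi)=\tfrac12\langle D^2v(\xi)\eta,\eta\rangle+o(|\eta|^2).
\end{equation}
The set of such $\eta$ has density one at the origin, and $D^2v(\xi)$ maps onto $T_xM_i$. Comparing \eqref{exp1} and \eqref{exp2}, we conclude that
\begin{equation}\label{affine}
K_x\subset b+(T_xM_i)^\perp,\qquad Q(\xi)=G-\langle A,\xi-b\rangle\quad\text{on }K_x.
\end{equation}

\medskip
\noindent\textbf{Step 4.} We integrate over the fibers.

The map $Dv$ is pointwise Lipschitz on $B'$. So $B'$ is a countable disjoint union of measurable sets on which $Dv$ is Lipschitz, see \cite[3.1.8]{Fe}. We apply (d) on each of them. Since $J_n(D^2v)=1/\det Q$, every measurable $\psi\ge0$ satisfies
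\[
\int_B\psi\,d\xi=\int_E\int_{K_x}\psi\det Q\,d\Hm^{N-n}\,d\Hm^n(x).
\]
Taking for $\psi$ an arbitrary function of $Dv$, and then the integrand in \eqref{trace}, we find
\begin{gather}
\int_{K_x}\det Q\,d\Hm^{N-n}=h(x)\qquad\text{for almost every }x\in E,\label{mass}\\
\int_E\frac\theta h\int_{K_x}\tr Q\,\det Q\,d\Hm^{N-n}\,d\Hm^n\le L.\label{cost}
\end{gather}

Define $t(x)>0$ by $2^{N-n}n^{-n}t^d=\frac12hJ_k$. By \eqref{affine} and Lemma \ref{slice}, the part of $K_x$ where $\tr Q\le t$ contributes at most $h/2$ to \eqref{mass}. So the inner integral in \eqref{cost} is at least $th/2$, and
\[
L\ge\frac12\int_E\theta t\,d\Hm^n=c\int_E\theta(hJ_k)^{\frac1d}d\Hm^n=c\,|B|^{\frac1d}I^{\frac{d-1}d},
\]
with $c=c(n,k,N)>0$. This proves \eqref{varineq}. Since $\Theta\ge1$, the case $k=1$ shows that $|A|^{1/n}$ is locally $\|V\|$-integrable.

\medskip
Finally, let $l_i=2^{2^i}$ and let $\Sigma_l$ be the hypersurfaces of Section \ref{sec:ex}. By \eqref{example}, we can place disjoint translates of the hypersurfaces $2^{-i}\Sigma_{l_i}$ in a bounded set. Their union is an integral varifold of finite mass, with total first variation at most $C\sum_i2^{-i(n-1)}$. For every $p>\frac1n$, the integral of $|A|^p$ over the $i$-th piece is at least
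\[
c(p)\,2^{-i(n-p)}\,l_i^{\frac{np-1}{n-1}},
\]
which tends to infinity.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} W. K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. (2) 95 (1972), 417--491.

\bibitem{Br} S. Brendle, \emph{The isoperimetric inequality for a minimal submanifold in Euclidean space}, J. Amer. Math. Soc. 34 (2021), 595--603.

\bibitem{BE} S. Brendle and M. Eichmair, \emph{Proof of the Michael--Simon--Sobolev inequality using optimal transport}, J. Reine Angew. Math. 804 (2023), 1--10.

\bibitem{Bre} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991), 375--417.

\bibitem{Ca} X. Cabr\'e, \emph{Elliptic PDE's in probability and geometry: symmetry and regularity of solutions}, Discrete Contin. Dyn. Syst. 20 (2008), 425--457.

\bibitem{Cas} P. Castillon, \emph{Submanifolds, isoperimetric inequalities and optimal transportation}, J. Funct. Anal. 259 (2010), 79--103.

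\bibitem{Fe} H. Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{Il} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem{Me} U. Menne, \emph{Second order rectifiability of integral varifolds of locally bounded first variation}, J. Geom. Anal. 23 (2013), 709--763.

\bibitem{MS} J. H. Michael and L. M. Simon, \emph{Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl. Math. 26 (1973), 361--379.

\bibitem{Sa1} M. Santilli, \emph{Second order rectifiability of varifolds of bounded mean curvature}, Calc. Var. Partial Differential Equations 60 (2021), arXiv:1907.02792.

\bibitem{Sa2} M. Santilli, \emph{The optimal isoperimetric inequality for varifolds}, arXiv:2609.24716.

\bibitem{Sc} R. Sch\"atzle, \emph{Quadratic tilt-excess decay and strong maximum principle for varifolds}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 171--231.

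\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{Ts} R. Tsiamis, \emph{The sharp isoperimetric inequality for varifolds in codimension two}, arXiv:2609.22447.

\bibitem{Vi} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\end{thebibliography}

\end{document}
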